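\documentclass[prl]{revtex4}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title{Hall Plateaux and Delocalization for Interacting Electrons Without a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study disordered fermions on a two-dimensional lattice, with short-range interactions of arbitrary strength and no assumption of a spectral gap. The disorder is required to couple, however weakly, to every local observable allowed by the conservation laws. We show that the Kubo Hall conductivity at any positive relaxation rate has a non-random thermodynamic limit, which is the same in all ground states and is continuous in the parameters of the Hamiltonian. We then prove that on any connected set of parameters where the electrons are localized, for example where the flux-averaged polarizability is bounded, the Hall conductivity is quantized and constant. Fractional values are included, with no assumption of topological order. It follows that localization must fail somewhere between any two different plateaux, and at some chemical potential below any non-zero plateau.
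\end{abstract}
\maketitle

A quantum Hall experiment shows three things. The Hall conductivity takes quantized values, it keeps each value while the electron density varies, and the sample conducts between one plateau and the next. Laughlin and Halperin explained all three through localization by disorder \cite{laughlin,halperin}, and for independent electrons all three are theorems. Bellissard, van Elst and Schulz-Baldes proved quantization and constancy wherever the localization length is finite \cite{bes} (see also \cite{ag}). Germinet, Klein and Schenker proved that localization fails somewhere in each weakly disordered Landau band \cite{gks}.

For interacting electrons, the Chern number argument quantizes the Hall conductance averaged over two fluxes \cite{as,ntw}. Hastings and Michalakis removed the average under the assumption of a spectral gap \cite{hm}. Their theorem has been simplified and extended \cite{bbdf,ks}, and its gapped setting is known to include weakly interacting band insulators \cite{gmp,hastings-free,drs,butterfly}. A gap freezes the density, however, so these results do not describe plateaux or the transitions between them. Hastings proved quantization under a many-body mobility gap, formulated as a locality property of the low-energy dynamics \cite{hastings-mob}. In this paper we prove quantization, constancy and delocalization together. We know of no earlier proof of the last two at arbitrary interaction strength.

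We first describe the model. Each site $x\in\Z^2$ carries $m$ fermion modes and a number operator $q_x$. An operator is \emph{neutral} if it commutes with the total charge. Neutral operators on disjoint sets commute. The Hamiltonian is
\be\label{H}
H=\sum_x \Phi_x(u)+\sum_x\sum_{b=1}^\infty \epsilon_b\,\eta_{x,b}\,O_{x,b},
\ee
and we make the following assumptions.
\begin{enumerate}
\item The $\Phi_x(u)$ are the translates of a local, self-adjoint, neutral operator which is an affine function of parameters $u\in\R^n$. It contains the hopping, the interaction and the term $-\mu q_x$, and $\mu$ is one of the parameters. A rational magnetic flux is allowed, by treating a magnetic unit cell as one site.
\item The $O_{x,b}$ are the translates of self-adjoint neutral operators of norm at most one, supported within distance $r_b\ge1$ of $x$. The amplitudes satisfy $\epsilon_b>0$ and $\sum_b\epsilon_be^{\kappa r_b}<\infty$ for some $\kappa>0$. The $\eta_{x,b}$ are independent, and $\eta_{x,b}$ has a positive $C^1$ density $p_b$ on $(-1,1)$.
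\item The disorder is generic: the real span of the $O_{x,b}$ is the self-adjoint part of an algebra $\B$ of local operators which contains every $q_x$ and $\Phi_x(u)$.
\end{enumerate}
One may take $\B$ to be all local neutral operators, or only those which respect a further on-site symmetry, such as spin rotation.

We place (\ref{H}) on the torus $T=(\Z/L\Z)^2$, using the variables with $x\in[0,L)^2$ and keeping the terms with $r_b<L/4$. Let $E_0$ be the lowest energy on the whole Fock space. The \emph{excess energy density} of a state $\rho$ is $L^{-2}(\Tr\rho H-E_0)$.

Let $H(\theta)$, $\theta\in\R^2$, be the Hamiltonian with the uniform vector potential $\theta/L$; it is defined in the next section. Write $\partial_k=\partial/\partial\theta_k$ and $\tau_t(A)=e^{itH(\theta)}Ae^{-itH(\theta)}$. For $\omega>0$ define the \emph{Kubo operator}
\be\label{M}
M_\omega(\theta)=2\pi i\left[\partial_1H,\ \int_{-\infty}^\infty\frac{e^{-\omega|t|}}{2\omega}\,\tau_t(\partial_2H)\,dt\right].
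\ee
In a stationary state its expectation is the Kubo Hall conductivity at relaxation rate $\omega$, in units of $e^2/h$; see (\ref{kubo}).

It remains to say what localization means. A \emph{branch of rank $q$} is a smooth family of rank-$q$ projections $P(\theta)$ which commute with $H(\theta)$ and are $2\pi$-periodic up to the large gauge transformations (\ref{periodic}). The main example is the projection onto the lowest $q$ levels, when these do not cross the others. We say that a sequence of branches has \emph{low energy} if the excess energy density of $P(\theta)/q$ tends to zero as $L\to\infty$, uniformly for $\theta\in[0,2\pi]^2$. Let $|a\rangle$ and $|n\rangle$ run over orthonormal eigenbases of $H(\theta)$ in the range and in the kernel of $P(\theta)$. Put $\nu_{na}=E_n-E_a$ and
\be\label{w}
w(P,\theta,\omega)=\frac1q\sum_{k=1,2}\sum_{a,n}|\langle n|\partial_kP|a\rangle|^2\,\frac{\omega^2}{\nu_{na}^2+\omega^2}.
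\ee
We write $\bar w(P,\omega)$ for the average of $w$ over $\theta\in[0,2\pi]^2$.

For a non-degenerate ground state, $\bar w$ is the low-frequency part of the integral $\int\operatorname{Re}(\sigma_{xx}+\sigma_{yy})(\nu)\,d\nu/\nu$, up to a constant factor. This integral measures the localization length in Kohn's theory of the insulating state \cite{kohn,swm}. Moreover,
\be\label{alpha}
\bar w(P,\omega)\le\frac{\omega}{2}\,\alpha(P),\qquad
\alpha(P)=\int_{[0,2\pi]^2}\frac{d^2\theta}{4\pi^2}\,\frac1q\sum_{k,a,n}\frac{|\langle n|\partial_kP|a\rangle|^2}{|\nu_{na}|},
\ee
and for a ground state $\alpha$ is proportional to the static polarizability per unit area.

Let $W_q(u,\omega)$ be the infimum of all $w_0$ with the following property: for a set of samples $\eta$ which is not null, there is a low-energy sequence of rank-$q$ branches, along some sizes $L\to\infty$, with $\bar w(P,\omega)\le w_0$. If there is no such $w_0$ we put $W_q=\infty$. We say that the system is \emph{localized on $\U\subset\R^n$ with multiplicity $q$} if
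\be\label{loc}
\lim_{\omega\to0}\ \sup_{u\in\U}W_q(u,\omega)=0 .
\ee
By (\ref{alpha}), it is enough that with probability bounded away from zero there are low-energy branches whose polarizability is bounded, uniformly in $L$ and in $u\in\U$.

\begin{theorem}\label{main}
Let $H$ satisfy assumptions 1--3.
\begin{enumerate}[(i)]
\item For each $u$ and $\omega>0$ there is a non-random number $\sigma_\omega(u)$ such that, almost surely,
$$\Tr\rho_LM_\omega(0)\to\sigma_\omega(u)$$
for every sequence of states $\rho_L$ whose excess energy density tends to zero. The function $u\mapsto\sigma_\omega(u)$ is continuous.
\item For every $u$, $\omega$ and $q$,
\be\label{mainbound}
\dist\big(\sigma_\omega(u),\,\Z/q\big)\le2\pi\,W_q(u,\omega).
\ee
\item If the system is localized with multiplicity $q$ on a connected set $\U$, then the Hall conductivity $\sigma(u)=\lim_{\omega\to0}\sigma_\omega(u)$ exists on $\U$, is constant there, and belongs to $\Z/q$.
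\end{enumerate}
\end{theorem}

Part (iii) is the plateau theorem. Its consequence for transitions needs no hypothesis on the region between the plateaux.

\begin{cor}[Delocalization]\label{deloc}
Let $u_t$, $t\in[0,1]$, be a continuous path, and suppose that $\sigma(u_0)$ and $\sigma(u_1)$ exist and are different. Then the path contains a point which has no neighborhood on which the system is localized, with any multiplicity. In particular, if $\sigma(\mu_1)\neq0$ for some chemical potential $\mu_1$, then there is such a point with $\mu\le\mu_1$ and the other parameters unchanged.
\end{cor}

We comment on the assumptions. No lower bound is placed on the amplitudes $\epsilon_b$. One may start from a Hofstadter--Hubbard model with a random potential and take all the remaining $\epsilon_b$ as small and as rapidly decaying as one likes. They must be non-zero, so the model with a random potential alone is not covered by Theorem \ref{main}. Their role is to exclude a first-order transition from one Hall insulator directly to another. Such a transition would change $\sigma$ with no loss of localization, and it has no counterpart for independent electrons.

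Condition (\ref{loc}) is a hypothesis, as it is in \cite{bes}. It involves a flux average of the longitudinal response, while the conclusion concerns the Hall conductivity at $\theta=0$. Hastings and Michalakis assume a gap only at $\theta=0$ and obtain a stretched exponential error. We assume no gap and obtain no rate in $L$. Neither theorem contains the other.

\subsection*{Sketch of the main argument.}

The proof has three steps. First, for fixed $\omega$ the Kubo operator is a spatial average of quasi-local observables, with or without a gap. It changes by only $O(1/L)$ as $\theta$ varies, and on any branch its expectation differs from the Berry curvature by at most $2\pi w$. Using locality to compare the curvature at different fluxes is the central idea of \cite{hm}.

Second, we show that every such spatial average takes a single value on all states of small excess energy density. This is a rounding theorem of the kind predicted by Imry and Ma \cite{im}. It was proved for classical systems by Aizenman and Wehr \cite{aw}, and for quantum systems by Greenblatt, Aizenman and Lebowitz \cite{gal}; see also \cite{answ,dhp}. Their theorems concern the observable conjugate to a random coupling. The Kubo operator is built from the random dynamics, so its coefficients are themselves nonlinear functions of the disorder. Proposition \ref{round} treats observables of this kind. We keep the Aizenman--Wehr comparison between a boundary energy and a bulk fluctuation, and carry it out by an integration by parts along a disorder-dependent vector field. This is the main step, and the only one where the dimension of space is essential.

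Third, we average over $\theta$. The curvature gives a Chern number divided by $q$, and the Kubo operator gives $\sigma_\omega(u)$. The second step also makes $\sigma_\omega$ continuous in $u$. A continuous function that stays close to $\Z/q$ cannot move from one of its points to another.

The letter $C$ denotes constants independent of $L$, $\theta$ and $\eta$. They may depend on the model, on $\omega$, and on a compact set containing $u$.

\section{The twists and the Kubo operator}

Let $O$ be a term of $H$. Lift its support to a ball in $\Z^2$, put $X_k=\sum_x x_kq_x$ with the sum over that ball, and define
$$O(\theta)=e^{i\theta\cdot X/L}\,O\,e^{-i\theta\cdot X/L}.$$
Since $O$ is neutral, this does not depend on the lift. The sum of the twisted terms is $H(\theta)$. With $T_k=\exp(2\pi i\sum_{x\in T}x_kq_x/L)$ we have $H(\theta+2\pi e_k)=T_kH(\theta)T_k^\dagger$. The periodicity required of a branch is
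\be\label{periodic}
P(\theta+2\pi e_k)=T_kP(\theta)T_k^\dagger .
\ee
We will also use a quasi-adiabatic generator \cite{hastings-lsm,hw}, with an exponential filter:
\be\label{K}
K_{k,\omega}(\theta)=\frac12\int_{-\infty}^\infty\operatorname{sgn}(t)\,e^{-\omega|t|}\,\tau_t(\partial_kH)\,dt .
\ee
The following lemma uses only the Lieb--Robinson bound and is proved in the Appendix.

\begin{lemma}[Locality]\label{local}
Fix $\omega,\omega'>0$ and a compact set of parameters $u$.
\begin{enumerate}[(a)]
\item We have $\|\partial_kH\|\le CL$, $\|[\partial_kH,[H,\partial_kH]]\|\le C$, and
$$\|M_\omega\|\le C,\qquad\|\partial_kM_\omega\|\le C/L,\qquad\|[K_{k,\omega'},M_\omega]\|\le C/L .$$
\item For every $\varepsilon>0$ there is a finite sum of operators of the form
\be\label{avg}
A_L=\frac1{L^2}\sum_{x\in T}f_x\,O_{x,b}
\ee
which is within $\varepsilon$ of $M_\omega(0)$ in norm, for all $\eta$ and all large $L$. Here $f_x$ is the translate of a real polynomial $f$ in $u$ and finitely many of the variables $\eta$.
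\end{enumerate}
\end{lemma}

\subsection{Comparison with the Berry curvature}

The finite-volume Hall conductance of a branch is its Berry curvature per state,
\be\label{curv}
F(P,\theta)=\frac{2\pi i}{q}\Tr P[\partial_1P,\partial_2P].
\ee
The unitaries $T_1$ and $T_2$ commute and do not depend on $\theta$. By (\ref{periodic}), the range of $P$ therefore defines a vector bundle over the flux torus, with connection $P\,d$. Its Chern number $c(P)$ is an integer, and \cite{as,ntw}
\be\label{chern}
\int_{[0,2\pi]^2}\frac{d^2\theta}{4\pi^2}\,F(P,\theta)=\frac{c(P)}q .
\ee

\begin{lemma}\label{compare}
For every branch, every $\theta$ and every $\omega>0$,
\be\label{cmp}
\left|F(P,\theta)-\frac1q\Tr P(\theta)M_\omega(\theta)\right|\le2\pi\,w(P,\theta,\omega).
\ee
\begin{proof}
The Fourier transform of $e^{-\omega|t|}/2\omega$ is $1/(\nu^2+\omega^2)$. For an eigenvector $|a\rangle$ this gives the Kubo formula
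\be\label{kubo}
\langle a|M_\omega|a\rangle=2\pi i\sum_{j}\frac{\langle a|\partial_1H|j\rangle\langle j|\partial_2H|a\rangle-\mathrm{c.c.}}{(E_j-E_a)^2+\omega^2},
\ee
where $j$ runs over a complete eigenbasis. Sum over $a$ in the range of $P$. The terms with $j$ in the range of $P$ cancel in pairs. For the others, differentiating $[H,P]=0$ gives
\be\label{dP}
\langle n|\partial_kH|a\rangle=-\nu_{na}\langle n|\partial_kP|a\rangle .
\ee
The operator $\partial_kP$ has no matrix elements within the range of $P$, so
$$F(P,\theta)-\frac1q\Tr PM_\omega=\frac{2\pi i}q\sum_{a,n}\big(\langle a|\partial_1P|n\rangle\langle n|\partial_2P|a\rangle-\mathrm{c.c.}\big)\frac{\omega^2}{\nu_{na}^2+\omega^2}.$$
Now use $2|zz'|\le|z|^2+|z'|^2$.
\end{proof}
\end{lemma}

\section{Rounding for disorder-dependent observables}

Fix $u$, and let $S_L(\delta)$ be the set of states with excess energy density at most $\delta$. We call a sequence $A_L$ of random self-adjoint operators \emph{sharp} if there is a non-random number $\bar A$, its value, such that almost surely
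\be\label{sharp}
\lim_{\delta\to0}\ \limsup_{L\to\infty}\ \sup_{\rho\in S_L(\delta)}\big|\Tr\rho A_L-\bar A\big|=0 .
\ee
Finite sums of sharp sequences are sharp. Suppose that for every $\varepsilon>0$ there is a sharp sequence $A'_L$ with $\limsup_L\|A_L-A_L'\|\le\varepsilon$ almost surely. Then the values $\bar A'$ converge as $\varepsilon\to0$, and $A_L$ is sharp as well.

\begin{prop}\label{round}
Every sequence of the form (\ref{avg}) is sharp.
\end{prop}

The proof occupies the rest of this section, and $b$ is fixed throughout. Multiply $f$ by a smooth cutoff in the variable $\eta_{0,b}$ which vanishes near $\pm1$. This changes $A_L$ by at most a constant times the fraction of sites at which $\eta_{x,b}$ is near $\pm1$. By the law of large numbers that fraction can be made as small as we wish. We may therefore assume that $f$ is smooth, that $f$ and its first derivatives are bounded, and that $f$ vanishes when $\eta_{0,b}$ is near $\pm1$.

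\subsection{The energy density}

For $|s|\le1$ let $H^s=H+s\sum_xf_xO_{x,b}$, with ground state energy $E^s$. To each term of $H^s$ assign a \emph{footprint}: a ball containing its support and all the sites whose variables it depends on. For a square $\Lambda$ of side $\ell$, let $H^s_\Lambda$ be the sum of the terms with footprint inside $\Lambda$. Let $H^s_\out$ be the sum of those with footprint disjoint from $\Lambda$. Their ground state energies are $E^s_\Lambda$ and $E^s_\out$. The remaining terms have total norm at most $C\sum_{b'}\epsilon_{b'}(\ell r_{b'}+r_{b'}^2)+C\ell$. Hence
\be\label{cut}
\|H^s-H^s_\Lambda-H^s_\out\|\le C\ell,\qquad
\Big\|H^s_\Lambda-H^0_\Lambda-s\sum_{x\in\Lambda}f_xO_{x,b}\Big\|\le C\ell .
\ee
Ground state energies of neutral operators on disjoint sets add.

\begin{lemma}\label{energy}
There is a non-random concave function $e(s)$ such that, for each $s$, both $L^{-2}E^s$ and $\ell^{-2}E^s_\Lambda$ converge to $e(s)$ almost surely and in $L^1$. Here $\Lambda=[0,\ell)^2$.
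\begin{proof}
Tile the torus with squares of side $\ell$, leaving an area at most $2L\ell$. Then $E^s$ is the sum of the energies of the squares, up to an error $C(L^2/\ell+L\ell)$. These energies are bounded, independent and identically distributed. So the upper and lower limits of $L^{-2}E^s$ are almost surely within $C/\ell$ of $\ell^{-2}\E E^s_\Lambda$. Letting $\ell\to\infty$ proves convergence. The energy $E^s_\Lambda$ differs from that of the torus of side $\ell$ by at most $C\ell$, so it has the same limit. Convergence in $L^1$ follows from boundedness. Finally, $E^s$ is a minimum of affine functions of $s$, and so is concave.
\end{proof}
\end{lemma}

Let $e_+\le e_-$ be the right and left derivatives of $e$ at $s=0$. For $\rho\in S_L(\delta)$, the variational principle gives
$$E^s\le E^0+\delta L^2+sL^2\Tr\rho A_L .$$
Divide by $sL^2$ and let $L\to\infty$, then $\delta\to0$, then $s\to0$ from either side. We find that $\Tr\rho A_L$ is asymptotically confined to $[e_+,e_-]$, uniformly in $\rho$. To prove Proposition \ref{round} it remains to show that $e_+=e_-$.

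\subsection{Two competing ground states}

For each $\ell$ choose $L=L(\ell)>4\ell$ so large that
\be\label{Lchoice}
\big|L^{-2}\E E^s-e(s)\big|\le\ell^{-2}\qquad\text{for }s=0,\ \pm1/\ell .
\ee
We use the superscripts $\pm$ for $s=\pm1/\ell$. Let $\langle\cdot\rangle^\pm$ be the state given by the normalized ground state projection of $H^\pm$, and set
$$A^\pm=\frac1{\ell^2}\sum_{x\in\Lambda}f_x\langle O_{x,b}\rangle^\pm .$$
The field $\pm1/\ell$ is strong enough to select a phase on the large torus. Inside $\Lambda$ its total norm is only of the order of the perimeter. Thus (\ref{cut}) gives $\|H^\pm-H^0_\Lambda-H^\pm_\out\|\le C\ell$, and therefore
\be\label{split}
\big|E^\pm-E^0_\Lambda-E^\pm_\out\big|\le C\ell,\qquad
\langle H^0_\Lambda\rangle^\pm\le E^0_\Lambda+C\ell .
\ee

\begin{lemma}\label{two}
As $\ell\to\infty$, we have $A^+\to e_+$ and $A^-\to e_-$ in $L^1$.
\begin{proof}
We treat $A^+$; the other case has the signs reversed. Using $\langle\cdot\rangle^+$ as a trial state for $H^0$ gives $\langle A_L\rangle^+\le\ell L^{-2}(E^+-E^0)$. The law of the disorder on the torus is translation invariant, so $\E A^+=\E\langle A_L\rangle^+$. By (\ref{Lchoice}) and concavity,
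\be\label{mean}
\E A^+\le\ell\,\big(e(1/\ell)-e(0)\big)+2/\ell\le e_++2/\ell .
\ee
Now fix $s\in(0,1]$ and use the same state as a trial state for $H^s_\Lambda$. By (\ref{cut}) and (\ref{split}),
$$A^+\ge\frac{E^s_\Lambda-E^0_\Lambda}{s\ell^2}-\frac C{s\ell}.$$
The right side converges in $L^1$ to $(e(s)-e(0))/s$, which tends to $e_+$ as $s\to0$. Hence $\E\max(e_+-A^+,0)\to0$. Together with (\ref{mean}), this proves the claim.
\end{proof}
\end{lemma}

\subsection{Integration by parts}

\begin{lemma}\label{nokink}
We have $e_+=e_-$.
\begin{proof}
Define
$$Y=\frac1\ell\Big[(E^--E^+)-(E^-_\out-E^+_\out)\Big],\qquad
D=\frac1\ell\sum_{x\in\Lambda}f_x\,\frac{\partial}{\partial\eta_{x,b}} .$$
By (\ref{split}), $|Y|\le C_1$ with $C_1$ independent of $\ell$.

The energies $E^\pm_\out$ do not depend on the variables in $\Lambda$. The energies $E^\pm$ are Lipschitz functions of $\eta_{x,b}$. Wherever the derivative exists, the Hellmann--Feynman formula holds in any ground state and gives
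$$\frac{\partial E^\pm}{\partial\eta_{x,b}}=\epsilon_b\langle O_{x,b}\rangle^\pm+O(1/\ell).$$
The error comes from the boundedly many coefficients $\pm f_y/\ell$ that depend on $\eta_{x,b}$. Hence $DY=\epsilon_b(A^--A^+)+O(1/\ell)$ almost surely, and by Lemma \ref{two},
\be\label{DY}
DY\to g:=\epsilon_b(e_--e_+)\ge0\qquad\text{in }L^1 .
\ee

Since $f_x$ vanishes when $\eta_{x,b}$ is near $\pm1$, we can integrate by parts without boundary terms. For every bounded $\varphi$ which is Lipschitz in these variables,
\be\label{ibp}
\E[D\varphi]=\E[\varphi Z],\qquad
Z=-\frac1\ell\sum_{x\in\Lambda}\left(\frac{\partial f_x}{\partial\eta_{x,b}}+f_x\,\frac{p_b'(\eta_{x,b})}{p_b(\eta_{x,b})}\right).
\ee
The $\ell^2$ summands in $Z$ are bounded and have mean zero. Each depends on the disorder within a fixed distance of $x$, so they split into a fixed number of families of independent variables. H\"older's inequality and Hoeffding's lemma give
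\be\label{subg}
\ln\E e^{\lambda Z}\le C_2\lambda^2\qquad\text{for all }\lambda>0,
\ee
with $C_2$ independent of $\ell$. Two dimensions enter here: the same factor $1/\ell$ normalizes the boundary energy $Y$ and the bulk fluctuation $Z$.

Fix $N>0$, and let $\E_N$ denote expectation with respect to the density $e^{NY}/\E e^{NY}$. This density is at most $e^{2C_1N}$. Taking $\varphi=e^{NY}$ in (\ref{ibp}) gives
$$N\,\E_N[DY]=\E_N[Z].$$
By Jensen's inequality, the bound on the density, and (\ref{subg}),
$$\lambda\,\E_N[Z]\le\ln\E_Ne^{\lambda Z}\le2C_1N+C_2\lambda^2 .$$
Choosing $\lambda=\sqrt N$, we obtain
$$\E_N[DY]\le\frac{2C_1+C_2}{\sqrt N}.$$
At fixed $N$ the density is bounded uniformly in $\ell$, so (\ref{DY}) shows that the left side tends to $g$ as $\ell\to\infty$. Letting $N\to\infty$ gives $g=0$. Since $\epsilon_b>0$, it follows that $e_+=e_-$.
\end{proof}
\end{lemma}

This completes the proof of Proposition \ref{round}.

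\section{Proof of main theorem}

\begin{proof}[Proof of (i)]
By Lemma \ref{local}(b) and Proposition \ref{round}, the sequence $M_\omega(0)$ is sharp. Let $\sigma_\omega(u)$ be its value. The convergence in (i) follows from (\ref{sharp}).

For continuity, note that the Hamiltonians at $u$ and $u'$ differ in norm by at most $C|u-u'|L^2$. So a ground state at $u'$ has excess energy density at most $2C|u-u'|$ at $u$. By (\ref{sharp}), its expectation of the Kubo operator at $u$ tends to $\sigma_\omega(u)$, when $L\to\infty$ and then $u'\to u$. Its expectation of the Kubo operator at $u'$ tends to $\sigma_\omega(u')$ as $L\to\infty$. By Lemma \ref{local}(b), the norm of the difference of these two operators tends to zero when $L\to\infty$ and then $u'\to u$. Hence $\sigma_\omega(u')\to\sigma_\omega(u)$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $w_0>W_q(u,\omega)$ and fix $0<\omega'\le\omega$. The set of samples in the definition of $W_q$ is not null. So it contains a sample for which (\ref{sharp}) holds for both $M_\omega(0)$ and $M_{\omega'}(0)$. For this sample take a low-energy sequence of rank-$q$ branches with $\bar w(P,\omega)\le w_0$.

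By Lemma \ref{local}(a), $\|M_{\omega'}(\theta)-M_{\omega'}(0)\|\le C/L$ on $[0,2\pi]^2$. By (\ref{sharp}), the expectation $\Tr P(\theta)M_{\omega'}(\theta)/q$ therefore tends to $\sigma_{\omega'}(u)$, uniformly in $\theta$. The weight $w$ increases with its last argument, so Lemma \ref{compare} gives
\be\label{pointwise}
\big|F(P,\theta)-\sigma_{\omega'}(u)\big|\le2\pi\,w(P,\theta,\omega)+o(1),
\ee
uniformly in $\theta$. Averaging and using (\ref{chern}),
\be\label{key}
\left|\frac{c(P)}q-\sigma_{\omega'}(u)\right|\le2\pi w_0+o(1).
\ee
The case $\omega'=\omega$ proves (\ref{mainbound}).
\end{proof}

\begin{proof}[Proof of (iii)]
Comparing (\ref{key}) for $\omega'$ and for $\omega$ gives
$$|\sigma_{\omega'}(u)-\sigma_\omega(u)|\le4\pi\,W_q(u,\omega)\qquad\text{for }\omega'\le\omega .$$
Under (\ref{loc}), the functions $\sigma_\omega$ therefore converge uniformly on $\U$. The limit is continuous by (i) and takes values in $\Z/q$ by (ii). Since $\U$ is connected, the limit is constant.
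\end{proof}

The estimate (\ref{pointwise}) also controls the finite-volume Kubo conductance at a single flux, such as $\theta=0$. It is close to the plateau value whenever $w$ is small at that flux.

\section{Discussion and extensions}

\subsection{Delocalization between plateaux}

\begin{proof}[Proof of Corollary \ref{deloc}]
Fix an irrational number $z$ strictly between $\sigma(u_0)$ and $\sigma(u_1)$. For small $\omega$ it also lies between $\sigma_\omega(u_0)$ and $\sigma_\omega(u_1)$. By continuity there is $t(\omega)$ with $\sigma_\omega(u_{t(\omega)})=z$. Then (\ref{mainbound}) gives
\be\label{lower}
W_q(u_{t(\omega)},\omega)\ge\frac1{2\pi}\dist(z,\Z/q)>0\qquad\text{for every }q .
\ee
Let $t_c$ be a limit point of $t(\omega)$ as $\omega\to0$. By (\ref{lower}), condition (\ref{loc}) fails on every neighborhood of $u_{t_c}$, for every $q$.

For the last statement, note that the empty state is an eigenvector of every neutral term $O$. So $O$ minus that eigenvalue is at least $-2\|O\|$ times the charge in its support. For $\mu$ sufficiently negative, the empty state is therefore the ground state for all $\theta$. It forms a constant branch with $w=0$ and $F=0$, so $\sigma=0$ by (\ref{pointwise}). Apply the first part to the path in $\mu$.
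\end{proof}

Between two different integer plateaux we may instead take $z$ to be a half-integer. By (\ref{alpha}), for every small $\omega$ there is then a point of the path at which, almost surely, every low-energy sequence of rank-one branches satisfies
$$\liminf_{L\to\infty}\alpha(P)\ge\frac1{2\pi\omega}.$$
Thus the polarizability is unbounded along the path, unless level crossings prevent the existence of such branches altogether.

\subsection{Gapped systems and fractional values}

Suppose that for all $\theta$ the lowest $q$ levels have sub-extensive splitting and lie at least $\Delta$ below the rest of the spectrum. They form a low-energy branch. By (\ref{dP}) and Lemma \ref{local}(a),
\be\label{gapped}
w(P,\theta,\omega)\le\frac{\omega^2}{q\Delta^5}\sum_{k,a,n}\nu_{na}|\langle n|\partial_kH|a\rangle|^2
=\frac{\omega^2}{2q\Delta^5}\sum_k\Tr P\,[\partial_kH,[H,\partial_kH]]\le C\omega^2 .
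\ee
So $\sigma\in\Z/q$, and by part (i) each of the $q$ states separately has this conductivity. The order of limits, $L\to\infty$ before $\omega\to0$, discards the transitions among the $q$ states, as Thouless and Gefen prescribe \cite{tg}.

The fractional argument in \cite{hm} assumes topological order. Its authors explain the need for this with a system tuned to coexistence between fillings $1/3$ and $1/5$. Under assumption 3 such coexistence cannot occur, and no topological order assumption is needed.

Part (i) also applies at small positive temperature, since a Gibbs state at inverse temperature $\beta$ has excess energy density at most $(m\ln2)/\beta$. By (\ref{sharp}), its Kubo conductivity at rate $\omega$ tends to $\sigma_\omega$ when $L\to\infty$ and then $\beta\to\infty$.

\subsection{Two examples}

We use the stability of the free-fermion gap \cite{hastings-free,drs}. Suppose that a finite-range one-particle Hamiltonian has a gap at $\mu$. Then an even perturbation whose terms are sufficiently small and sufficiently rapidly decaying leaves a unique gapped ground state. The bounds are uniform in the volume and do not require translation invariance.

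First, take a band structure with Chern number $c\neq0$ below a gap, and put $\mu_1$ in that gap. Add a weak interaction and weak generic disorder. The gap stays open for all $\theta$ as these are switched on, so the Chern number of the ground state remains $c$. By (\ref{gapped}) and (\ref{key}), $\sigma(\mu_1)=c$. Corollary \ref{deloc} now shows unconditionally that localization fails at some $\mu\le\mu_1$. This applies to the disordered Hofstadter--Hubbard and Haldane--Hubbard models with weak generic couplings added. It is the interacting form of Halperin's conclusion that a Landau band must contain extended states \cite{halperin,gks}.

Second, add one immobile impurity orbital at each site, with a random energy spread over an interval that contains the band gap. Let $\B$ consist of the local neutral operators that commute with all the impurity occupations, and let all other couplings be weak. In each sector of fixed occupations the band electrons have a unique gapped ground state, for $\mu$ in a closed interval inside the gap. Choose a sector containing a ground state at $\theta=0$. Its lowest state defines a low-energy branch, since $\|H(\theta)-H(0)\|\le CL$. The current preserves the sector, so (\ref{gapped}) holds for this branch. The system is localized on the whole interval, while the impurity levels fill as $\mu$ rises. Thus (\ref{loc}) can hold in an interacting system whose density varies.

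\subsection{Quantization without disorder}

The quantization statement alone needs neither randomness nor translation invariance.

\begin{theorem}\label{clean}
Let $H_L$ be any sequence of Hamiltonians on the tori, made of neutral terms supported in balls of radius less than $L/4$, with uniformly bounded and exponentially decaying interactions. Let $P_L$ be branches of rank $q$ with $\lim_{\omega\to0}\limsup_{L\to\infty}\bar w(P_L,\omega)=0$. Then
$$\int_{[0,2\pi]^2}\left|F(P_L,\theta)-\frac{c(P_L)}q\right|d^2\theta\to0 .$$
\begin{proof}
The proof of Lemma \ref{local}(a) uses only the stated decay. By (\ref{K}) and (\ref{dP}),
$$\langle n|iK_{k,\omega'}|a\rangle=\frac{\nu_{na}^2}{\nu_{na}^2+\omega'^2}\,\langle n|\partial_kP|a\rangle .$$
So $R_k=\partial_kP-i[K_{k,\omega'},P]$ has squared Hilbert--Schmidt norm at most $2q\,w(P,\theta,\omega')$. Its rank is at most $2q$, so its trace norm is at most $2q\sqrt{w(P,\theta,\omega')}$.

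Put $G(\theta)=\Tr PM_\omega/q$. Then
$$q\,\partial_kG=\Tr P\,\partial_kM_\omega+i\Tr P[M_\omega,K_{k,\omega'}]+\Tr R_kM_\omega ,$$
and Lemma \ref{local}(a) gives
$$|\partial_kG|\le\frac{C(\omega,\omega')}L+C(\omega)\sqrt{w(P,\theta,\omega')} .$$
Apply the $L^1$ Poincar\'e inequality to $G$ on $[0,2\pi]^2$, and then use Lemma \ref{compare} and (\ref{chern}). The integral in the theorem is at most
$$C\,\bar w(P,\omega)+\frac{C(\omega,\omega')}L+C(\omega)\sqrt{\bar w(P,\omega')},$$
where the first constant is numerical. Let $L\to\infty$, then $\omega'\to0$, then $\omega\to0$.
\end{proof}
\end{theorem}

\subsection{Open questions}

We have not verified (\ref{loc}) for an interacting Anderson insulator in which all the electrons can hop. We do not know whether assumption 3 can be replaced by a random potential alone. Finally, Corollary \ref{deloc} concerns the response of large finite tori. It does not decide whether the spectral weight in (\ref{lower}) stays at positive frequencies as $L\to\infty$, and it gives no transport exponent of the kind obtained in \cite{gks}.

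\appendix
\begin{center}{\bf APPENDIX}\end{center}
\section{Locality estimates}

We prove Lemma \ref{local}. Twisting preserves the support and the norm of each term. The Lieb--Robinson bound for even fermionic interactions \cite{nsy} therefore holds uniformly in $L$, $\theta$ and $\eta$, and we use it in the following form. Let $B$ be even and supported within distance $r/2$ of $x$. Let $\tau^{(r)}_t$ be generated by the terms supported within distance $r$ of $x$. Then there are $v,\kappa'>0$ such that
\be\label{LR}
\|\tau_t(B)-\tau_t^{(r)}(B)\|\le C\|B\|\,e^{v|t|-\kappa'r}.
\ee

For a family $A=(A_x)_{x\in T}$ of even operators, let $|A|_p$ be the least constant with two properties. First, $\|A_x\|\le|A|_p$. Second, for every $r\geq0$, the operator $A_x$ is within $|A|_p(1+r)^{-p}$ of an even operator supported within distance $r$ of $x$. Call a family \emph{regular} if every $|A|_p$ is bounded uniformly in $L$, $\theta$, $\eta$ and $u$. We need two estimates:
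\be\label{reg}
\Big|\Big(\sum_y[A_x,B_y]\Big)_x\Big|_p\le C_p|A|_{p+3}|B|_{p+3},\qquad
|\tau_t(A)|_p\le C_p(1+|t|)^p|A|_p .
\ee
For the first, note that $\|[A_x,B_y]\|\le C_p|A|_{p+3}|B|_{p+3}(1+|x-y|)^{-p-3}$. Drop the terms with $|x-y|>r/2$, and in the others replace $A_x$ and $B_y$ by their approximants of radius $r/2$. For the second, when $r\ge2v|t|/\kappa'$, apply (\ref{LR}) to the approximant of $A_x$ of radius $r/2$. For smaller $r$ use the bound on the norm.

Write $\partial_kH=L^{-1}\sum_xj_{k,x}$, where $j_{k,x}$ is the sum of $i[X_k,O](\theta)$ over the terms $O$ attached to $x$. A commutator with $X_k$ increases the norm of a term by at most a power of its radius. So the terms of $H$, the currents $j_{k,x}$ and the derivatives $L\partial_{k'}j_{k,x}$ all form regular families. With (\ref{reg}), this proves the first two bounds in (a).

The filters in (\ref{M}) and (\ref{K}) decay exponentially. By (\ref{reg}) we can write
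$$K_{k,\omega'}=\frac1L\sum_x\mathsf{k}_x,\qquad
M_\omega=\frac1{L^2}\sum_x\mathsf{m}_x,\qquad
\mathsf{m}_x=2\pi i\int\frac{e^{-\omega|t|}}{2\omega}\sum_y[j_{1,x},\tau_t(j_{2,y})]\,dt,$$
with $\mathsf k$ and $\mathsf m$ regular. Hence $\|M_\omega\|\le C$ and $\|[K_{k,\omega'},M_\omega]\|\le CL^{-3}L^2$. Next, Duhamel's formula gives
$$\partial_k\tau_t(j_{2,y})=\tau_t(\partial_kj_{2,y})+i\int_0^t[\tau_{t'}(\partial_kH),\tau_t(j_{2,y})]\,dt' .$$
So $L\,\partial_k\tau_t(j_{2,y})$ is regular, with bounds polynomial in $t$. Thus $L\,\partial_k\mathsf m_x$ is regular, and $\|\partial_kM_\omega\|\le C/L$. This proves (a).

For (b), put $\theta=0$ and approximate $\mathsf m_x$ in four steps.
\begin{enumerate}
\item Restrict the integral to a bounded interval of $t$, and the sum to bounded $|x-y|$. The errors are small by (\ref{reg}).
\item Keep only finitely many terms in each current.
\item Using (\ref{LR}), replace the dynamics by that of a large fixed ball around $x$. Then discard the terms in this ball with large index $b$, whose total norm is small.
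\item Expand the remaining evolution, which has a bounded generator, to finite order in $t$.
\end{enumerate}
Each error can be made less than $\varepsilon/4$, uniformly in $\eta$, in $u$ and in large $L$. The result is the translate to $x$ of a fixed real linear combination of iterated commutators $i[\cdot,\cdot]$. Their entries are the operators $\Phi_y(u)$, $O_{y,b}$ and $q_y$, and their coefficients are polynomials in finitely many $\eta$. These commutators are self-adjoint elements of $\B$, and they depend polynomially on $u$. By assumption 3 they are finite linear combinations of the $O_{y,b}$. Summing over $x$, and shifting the summation variable in each term, gives a finite sum of operators of the form (\ref{avg}). \qed

\end{document}
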